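\documentclass{amsbook}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\bsl}{\backslash}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{section}{chapter}
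\numberwithin{equation}{chapter}

\begin{document}

\title{The intersection cohomology of Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge 2$. We compute the $\ell$-adic intersection cohomology of the Satake compactification of the Drinfeld modular varieties of rank $d$, over any global function field and at any level.

The global theorem (Theorem~\ref{thm:main}) says that it is the contribution of the discrete automorphic spectrum of $\GL_d$. This is the description conjectured by Laumon, and it is the counterpart of Zucker's conjecture for Shimura varieties.

The local theorem (Theorem~\ref{thm:stalk}) says that the stalks of the intersection complex have weight zero, and identifies them with the cohomology of arithmetic quotients of Bruhat--Tits buildings of smaller rank.
\end{abstract}

\maketitle
\tableofcontents

\chapter{Introduction}

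\section{Modular curves and Drinfeld modular curves}
The cohomology of an open modular curve has a cuspidal part and an Eisenstein part. Adding the cusps removes the Eisenstein part. What remains comes from square integrable automorphic forms: characters in degrees $0$ and $2$, and cusp forms in degree $1$.

Let $F$ be a global field of characteristic $p>0$, with a fixed place $\infty$. Drinfeld \cite{Dr} constructed moduli varieties of rank $d$ over $F$, which are smooth and affine of dimension $d-1$. For $d=2$ he found the same picture. The cusp forms that occur are those whose component at $\infty$ is the Steinberg representation.

\section{Zucker's conjecture}
In higher dimension the minimal compactification of a Shimura variety is singular, and one uses intersection cohomology. Zucker conjectured that it agrees with $L^2$-cohomology, and hence is described by the discrete spectrum. This was proved by Looijenga \cite{Lo} and by Saper and Stern \cite{SaS}. On the $\ell$-adic side, Pink \cite{Pi1} computed the direct image of the constant sheaf at the boundary, and Morel \cite{Mo} obtained the intersection complex from it by truncating weights.

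\section{The work of Laumon}
Laumon \cite{La} determined the alternating sum of the cohomology groups with compact support of Drinfeld modular varieties of any rank, using the trace formula. The answer contains many Eisenstein terms.

In Chapter~13 of that book he turns to the Satake compactification. By transposing Arthur's formula for $L^2$-Lefschetz numbers \cite{Ar}, he is led to conjecture that its intersection cohomology is given by the discrete spectrum. For the proper moduli varieties attached to division algebras, the corresponding description is due to Laumon, Rapoport and Stuhler \cite{LRS}.

The compactification was constructed by Kapranov \cite{Ka} for polynomial rings, and in general by Pink \cite{Pi2} and H\"aberli \cite{Hab}. As far as we know, the conjecture has remained open for $d\ge 3$.

\section{Our results}
We prove Laumon's prediction, degree by degree. The intersection cohomology of a connected component is the direct sum of the powers of the Hodge class and of the cuspidal part, which lies in degree $d-1$. The precise statements are in Section~\ref{sec:statement}.

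We also compute the intersection complex. Along a stratum of codimension $c$, its stalk is the cohomology of an arithmetic subgroup of $\GL_c(F)$. For $c\ge2$, the stalk thus consists of the constants in degree $0$ and a space of cusp forms in degree $c-1$.

\section{Outline of proof}
\subsection{}
We define a sheaf $\cF$ of Orlik--Solomon algebras on the Bruhat--Tits building, depending on a parameter $z$. Let $q$ be the cardinality of the residue field at $\infty$. For $z=1$, the cohomology of $\cF$ on an arithmetic quotient computes the cohomology of a $\mathbb{G}_m$-torsor over a Drinfeld modular variety. For $z=q^r$, it computes the cohomology of a punctured neighbourhood of a stratum of rank $r$ in a larger variety.

\subsection{}
Far out in a cusp, $\cF$ is constant in the direction of the cusp. Truncating by the Harder--Narasimhan polygon, we see that its cohomology is computed by one finite complex over $\Z[1/p][z^{\pm1}]$. So its Euler characteristic does not depend on $z$. This is how we pass between the local problem and the global one.

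\subsection{}
The theorems are then proved together, by induction on the rank. The global theorem in smaller ranks gives an identity between Euler characteristics. Read at $z=q^r$, this identity expresses a self-duality, which forces the stalks of the intersection complex to have weight zero. Once this is known, a class in intersection cohomology can be restricted to the boundary divisors. The hard Lefschetz theorem and Harder's vanishing theorem then give the global theorem in the next rank.

\section{Remarks}
\subsection{Earlier work}
For $z=1$, the sheaves we use are those of de Shalit \cite{dS}, which refine the work of Schneider and Stuhler \cite{SS}. The truncation of the quotient of the building goes back to Harder \cite{Har} and to Quillen and Grayson \cite{Gr}. Kondo and Yasuda \cite{KY} use it to study the Borel--Moore homology of these quotients, and we also use their description of the top homology by cusp forms.

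Separating weights at the boundary by a local Hecke operator is an idea of Looijenga \cite{Lo}. The uniqueness argument in Proposition~\ref{prop:B} is that of Kazhdan and Lusztig \cite{KL}. Lemma~\ref{lem:eis} serves as a Manin--Drinfeld theorem; such theorems in higher rank are due to Kapranov \cite{Ka} and Gekeler \cite{Ge}.

\subsection{An example}
For the ring $\mathbb{F}_q[T]$ and level $T$, the compactification is the variety of Pink and Schieder \cite{PS}. The quotients of the buildings are contractible, so Theorem~\ref{thm:stalk} says that this variety is a rational homology manifold. This agrees with the fact that modular matroids have Kazhdan--Lusztig polynomial $1$ \cite{EPW}.

\subsection{Scope}
We treat constant coefficients and the generic fibre. We determine the cohomology groups directly, and do not go through the conjectural trace formulas of \cite{La}. Laumon's theorem is used only at the very end, to recognize the Galois representations that occur.

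\section{Dictionary}
\begin{center}
\begin{tabular}{|p{30mm}|p{38mm}|p{42mm}|}
\hline
 & Shimura varieties & Drinfeld modular varieties\\
\hline
uniformization & Hermitian domain & Drinfeld's space $\Omega$\\
\hline
compactification & Baily--Borel & Kapranov, Pink, H\"aberli\\
\hline
structure at $\infty$ & Hodge decomposition & weights and monodromy at $\infty$\\
\hline
representations at $\infty$ & cohomological unitary & trivial and Steinberg\\
\hline
stalk of $Rj_*$ & arithmetic group with nilpotent Lie algebra cohomology & quotient of a building with the sheaf $\cF$\\
\hline
stalk of $\IC$ & middle weight truncation & weight zero part\\
\hline
\end{tabular}
\end{center}

\chapter{The Satake compactification}
In this chapter we fix notation, recall what we need about the compactification and about weights, and state the theorems.

\section{Lattices and norms}
\subsection{}
Let $A\subset F$ be the ring of functions regular away from $\infty$, and let $\A^\infty$ be the ring of finite adeles. We normalize the absolute value so that $|F_\infty^\times|=q^{\Z}$. Let $C$ be the completion of an algebraic closure of $F_\infty$, and let $\Fb\subset C$ be the algebraic closure of $F$. We fix a prime $\ell\ne p$, an isomorphism $\Ql\cong\mathbb{C}$, and a nonzero proper ideal $I\subset A$.

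A \emph{lattice} is a finitely generated projective $A$-module $\Lambda$. We write $V=\Lambda\otimes_AF$ and $V_\infty=V\otimes_FF_\infty$, and we set
\[
\Gamma=\Gamma_\Lambda=\ker\bigl(\GL(\Lambda)\to\GL(\Lambda/I\Lambda)\bigr).
\]
This group lies in $\SL(V)$, and its finite subgroups are $p$-groups. Let $\Gr(\Lambda)$ be a set of representatives of the $\Gamma$-orbits of subspaces of $V$, including $0$ and $V$. It is finite.

For a subspace $W$ put $\Lambda_W=\Lambda\cap W$. After splitting $\Lambda_W\subset\Lambda$, the stabilizer of $W$ is $(\Gamma_{\Lambda_W}\times\Gamma_{\Lambda/\Lambda_W})\ltimes\Gamma_N$, where
\[
\Gamma_N=\Hom(\Lambda/\Lambda_W,I\Lambda_W)\subset N=\Hom(V_\infty/W_\infty,W_\infty).
\]

\subsection{}
The Bruhat--Tits building $X_\Lambda$ is the space of norms on $V_\infty$ up to scaling. We set $Y_\Lambda=\Gamma\bsl X_\Lambda$. For a norm $\nu$, the successive minimum $\mu_i(\nu)$ is the least $\rho$ such that the vectors of $\Lambda$ of norm at most $\rho$ span a space of dimension at least $i$. Up to bounded error, the logarithms of the minima are the negatives of the Harder--Narasimhan slopes.

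Let $W\ne 0,V$ have dimension $r$. Let $\nu_1$ and $\nu_2$ be the norms induced on $W_\infty$ and on $V_\infty/W_\infty$, and put
\[
\gap_W(\nu)=\mu_1(\nu_2)/\mu_r(\nu_1).
\]
Let $N_{\le}$ (resp.\ $N_<$) be the subgroup of $N$ of elements of operator norm $\le1$ (resp.\ $<1$). The norms that induce $\nu_1$ and $\nu_2$ form one $N$-orbit, with stabilizer $N_\le$.

\begin{lem}\label{lem:red}
There is $\alpha>1$, depending only on $A$, $I$ and the rank, with the following properties.
\begin{enumerate}
\item Suppose $\gap_W(\nu)\ge\alpha$. Then $\Gamma_N+N_<=N$, and every point of $W_\infty$ is at distance less than $\mu_1(\nu_2)$ from $I\Lambda_W$. The minima of $\nu$ are those of $\nu_1$ followed by those of $\nu_2$.
\item If $\mu_{r+1}(\nu)\ge\alpha\mu_r(\nu)$, there is a unique $W$ of dimension $r$ with $\gap_W(\nu)\ge\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
By the transference inequality (a form of the Riemann--Roch theorem), the dual of $\Lambda/\Lambda_W$ contains a basis of $(V/W)^*$ whose vectors have dual norm $O(1/\mu_1(\nu_2))$. Tensor these with $r$ independent vectors of $\Lambda_W$ of norm at most $\mu_r(\nu_1)$, and multiply by a fixed nonzero element of $I$. We get a basis of $N$ contained in $\Gamma_N$, with operator norms $O(1/\gap_W(\nu))$. As $F_\infty/A$ is compact, every element of $N$ is within $O(1/\gap_W(\nu))$ of $\Gamma_N$.

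In the same way, every point of $W_\infty$ is within $O(\mu_r(\nu_1))$ of $I\Lambda_W$. So a vector of $\Lambda/\Lambda_W$ has a lift to $\Lambda$ whose norm is at most the larger of its own norm and $O(\mu_r(\nu_1))$. Both assertions follow for large $\alpha$. In (2), $W$ is the span of the lattice vectors of norm at most $\mu_r(\nu)$.
\end{proof}

\section{Drinfeld modular varieties and their boundary}\label{sec:satake}
Let $\Omega_V$ be the analytic space of injective $F_\infty$-linear maps $x\colon V_\infty\to C$, up to scalars. The group $\Gamma$ acts freely on its classical points. Let $M_I$ be the moduli variety over $F$ of Drinfeld $A$-modules of rank $d$ with full level $I$ structure. Its geometric components are smooth affine varieties $M_\Lambda$, for lattices $\Lambda$ of rank $d$, with $M_\Lambda^{\an}=\Gamma_\Lambda\bsl\Omega_V$. This uniformization is defined over a finite extension of $F_\infty$ \cite{Dr}.

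We use the following facts on the Satake compactification $\Mb_I$ and its geometric components $j\colon M_\Lambda\hookrightarrow\Mb_\Lambda$. The first is from \cite{Pi2}. The other two are the analytic description of \cite{Hab}; see also \cite{Ka} and \cite[\S1]{Ge}.

\begin{itemize}
\item[(S1)] $\Mb_\Lambda$ is normal and projective. The Hodge line bundle $\omega$ extends to an ample line bundle on it. The discriminant trivializes a power of $\omega$ on $M_\Lambda$. The Hecke maps extend to finite maps and preserve $\omega$.

\item[(S2)] $\Mb_\Lambda(C)=\Gamma\bsl\coprod_{W\ne0}\Omega_W(C)$. This gives a stratification by the varieties $S_W\cong M_{\Lambda_W}$, for $0\neq W\in\Gr(\Lambda)$. The stratum $S_W$ has codimension $c_W=d-\dim W$. The evident map $\iota_W\colon\Mb_{\Lambda_W}\to\Mb_\Lambda$ is the normalization of the closure of $S_W$, and it preserves $\omega$. All of this is defined over $\Fb$.

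\item[(S3)] Let $W\ne0,V$ and let $c$ be large. Let $T_c\subset\Mb_\Lambda^{\an}$ consist of $S_W^{\an}$ and of the classes of the points $x\in\Omega_{W'}$, $W'\supsetneq W$, with $\gap_W(|x|)>c$. Then $T_c$ is open, and $x\mapsto x|_W$ is an analytic retraction $f\colon T_c\to S_W^{\an}$. If $s\in S_W(C)$, the sets $T_c\cap f^{-1}(O)$ form a basis of neighbourhoods of $s$, as $c$ grows and $O$ runs over the neighbourhoods of $s$ in $S_W^{\an}$.
\end{itemize}

Analytic spaces are taken in the sense of Berkovich. We use his base change, continuity and comparison theorems for \'etale cohomology with coefficients in $\Z/\ell^n$ \cite{Be}.

\section{Weights}\label{sec:weights}
\subsection{}
Algebraic varieties are over $\Fb$, and coefficients are in $\Ql$ unless indicated. Each variety or sheaf we consider is defined over a finite extension $F'$ of $F$, which we enlarge freely. It spreads out over a curve over a finite field, so the theory of weights applies \cite{De,BBD}. We write $\gr_iE$ for the weight $i$ graded piece of a mixed representation $E$ of $\Gal(\Fb/F')$.

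The complex $\IC$ is normalized to be $\Ql$ in degree $0$ on the open stratum. The group $\IH^i(\Mb_\Lambda)$ is pure of weight $i$, and the hard Lefschetz theorem holds for $\eta=c_1(\omega)$.

\subsection{}
We need a second kind of weight. The inclusion $\Fb\subset C$ determines a place of $F'$ above $\infty$. Choose a geometric Frobenius element there, and let $E[i]$ be the sum of its generalized eigenspaces of weight $i$. We call $E[i]$ the part of \emph{$\infty$-weight} $i$. The monodromy operator at this place gives maps $\theta\colon E[i]\to E[i-2]$. Deligne's theorem \cite[1.8.4]{De} says:
\begin{equation}\label{eq:WM}
\text{if $E$ is pure of weight $w$, then }\ \theta^k\colon E[w+k]\xrightarrow{\ \sim\ }E[w-k]\quad(k\ge0).
\end{equation}

If all the $\infty$-weights of $E$ are even, we put $[E]=\sum_k\dim E[2k]\,t^k$. For a graded representation we take the alternating sum. We say that a mixed $E$ is \emph{of Tate type} if $\gr_iE=(\gr_iE)[i]$ for all $i$, and $\gr_iE=0$ for odd $i$. Then $[E]$ records the ordinary weights as well.

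\section{Statement of the theorems}\label{sec:statement}
Let $\chi$ run over the characters of $F^\times\bsl\A_F^\times/F_\infty^\times$. By \cite{Dr},
\[
\varinjlim_IH^0(M_{I,\Fb})=\bigoplus_\chi(\chi\circ\det)\otimes\sigma(\chi),
\]
where $\sigma(\chi)$ corresponds to $\chi$ by class field theory.

Let $\pi=\pi^\infty\otimes\pi_\infty$ run over the cuspidal automorphic representations of $\GL_d(\A_F)$ whose component $\pi_\infty$ is the Steinberg representation. Laumon \cite{La} shows that the multiplicity of $\pi^\infty$ in $\sum_i(-1)^i\varinjlim_IH^i_c(M_{I,\Fb})$ is $(-1)^{d-1}\sigma(\pi)$. Here $\sigma(\pi)$ is the $d$-dimensional Galois representation attached to $\pi$ by the Langlands correspondence, in his normalization.

\begin{thm}\label{thm:main}
Let $d\ge2$. As a representation of $\GL_d(\A^\infty)\times\Gal(\Fb/F)$, the group $\varinjlim_I\IH^i(\Mb_{I,\Fb})$ is the direct sum of
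\begin{enumerate}
\item $\bigoplus_\chi(\chi\circ\det)\otimes\sigma(\chi)(-k)$, if $i=2k$ with $0\le k\le d-1$, and
\item $\bigoplus_\pi\pi^\infty\otimes\sigma(\pi)$, if $i=d-1$.
\end{enumerate}
It is zero if neither condition holds.
\end{thm}

The case of an arbitrary level follows by taking invariants. We deduce Theorem~\ref{thm:main} from the following statement about one component. Write $H^*_!$ for the image of $H_c^*$ in $H^*$.

\begin{thm}\label{thm:comp}
Let $\Lambda$ have rank $d\ge2$. The primitive part of $\IH^i(\Mb_\Lambda)$ is zero for $0<i<d-1$. For $i=d-1$, it is the image of $H_c^{d-1}(M_\Lambda)$, and it maps isomorphically onto $H^{d-1}_!(M_\Lambda)$. Thus
\[
\IH^*(\Mb_\Lambda)=\Ql[\eta]/(\eta^d)\oplus H_!^{d-1}(M_\Lambda).
\]
\end{thm}

\begin{thm}\label{thm:stalk}
Let $s\in S_W(\Fb)$. For every $b$, the $b$-th cohomology group of the stalk $\IC_s$ is of Tate type and of weight $0$, and it is isomorphic to $H^b(Y_{\Lambda/\Lambda_W},\Ql)$.
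\end{thm}

Here $Y_0$ is a point.

\chapter{Some sheaves on the Bruhat--Tits building}
This chapter contains no algebraic geometry. We define the sheaves $\cF$ and $\cH$, show that their cohomology on $Y_\Lambda$ is computed by a finite complex, and construct some sections. Throughout, $\Lambda$ has rank $d\ge1$, and $R=\Z[1/p][z^{\pm1}]$.

\section{Definition of the sheaves}
\subsection{}
Let $\nu$ be a norm on $V_\infty$. Let $\cF_\nu$ be the quotient of the exterior $R$-algebra on symbols $[\lambda]$, for $0\ne\lambda\in V_\infty$, by the relations
\begin{itemize}
\item[(R1)] $[a\lambda]=z^{\log_q|a|}[\lambda]$ for $a\in F_\infty^\times$;
\item[(R2)] $[\lambda_1][\lambda_2]+[\lambda_2][\lambda_3]+[\lambda_3][\lambda_1]=0$ if $\lambda_1+\lambda_2+\lambda_3=0$;
\item[(R3)] $[\lambda]=[\lambda']$ if $\nu(\lambda-\lambda')<\nu(\lambda)$.
\end{itemize}
The inequality in (R3) depends only on the open simplex containing $\nu$, and it remains true on the star of that simplex. So the $\cF_\nu$ are the stalks of an equivariant sheaf $\cF=\bigoplus_k\cF^k$ of graded algebras on $X_\Lambda$, constructible for the simplicial structure.

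We use the same letter for the sheaf on $Y_\Lambda$ whose stalks are the invariants under the stabilizers. The stabilizers are finite $p$-groups, so taking invariants is exact and commutes with extension of scalars. For $z_0\in\Z[1/p]^\times$, we write $\cF(z_0)$ for the specialization at $z=z_0$.

\subsection{}
Choose a $\nu$-orthogonal basis $e_1,\dots,e_d$ of $V_\infty$, and put $\rho_i=\nu(e_i)$. Let $B_i$ be the finite set of vectors of norm $\rho_i$ in $e_i+\sum_{k<i}F_\infty e_k$, taken modulo vectors of norm less than $\rho_i$. A \emph{standard monomial} is a product $\prod_{i\in J}[\lambda_i]$ with $J\subset\{1,\dots,d\}$ and $\lambda_i\in B_i$.

\begin{lem}\label{lem:basis}
The standard monomials form an $R$-basis of $\cF_\nu$.
\end{lem}

\begin{proof}
By (R1) and (R3), each symbol is a power of $z$ times the symbol of an element of some $B_i$. If $\lambda\neq\lambda'$ lie in the same $B_i$, then (R2) expresses $[\lambda][\lambda']$ as $\pm([\lambda]-[\lambda'])[\lambda-\lambda']$, and $\lambda-\lambda'$ involves only the $e_k$ with $k<i$. By induction the standard monomials span.

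For $1\le\rho<q$, let $E_\rho=\{\nu\le\rho\}/\{\nu<\rho\}$, a vector space over the residue field. Each $\lambda\neq0$ determines a line in one of the $E_\rho$. Send $[\lambda]$ to $z^{\lfloor\log_q\nu(\lambda)\rfloor}$ times the class of this line. This defines a homomorphism from $\cF_\nu$ to the tensor product of the Orlik--Solomon algebras of the projective geometries of the $E_\rho$. Up to units, it sends the standard monomials to the basis of monomials without broken circuits \cite[Chapter~3]{OT}. So they are independent.
\end{proof}

The proof shows that $\cF_\nu$ is this tensor product. The parameter $z$ is seen only in the way the stalks are glued.

\subsection{}
On $\cF(1)$ there is an odd derivation $\partial$ with $\partial[\lambda]=1$ for all $\lambda$. Let $\cH$ be its kernel; this is de Shalit's coefficient system. We have exact sequences
\begin{equation}\label{eq:FH}
0\to\cH^k\to\cF(1)^k\xrightarrow{\ \partial\ }\cH^{k-1}\to0,
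\end{equation}
which are split on the stalk at $\nu\in X_\Lambda$ by multiplication by $[e_1]$. The products $\prod_{i\in J}([\lambda_i]-[e_1])$, with $1\notin J$ and $\lambda_i\in B_i$, form a basis of $\cH_\nu$.

\section{Finiteness}
\begin{prop}\label{prop:finite}
For each $k$ there is a bounded complex $P^k$ of finitely generated projective $R$-modules, in degrees $\ge0$, such that
\[
R\Gamma(Y_\Lambda,\cF^k\otimes_RB)\cong P^k\otimes_RB
\]
naturally in the $R$-module $B$. The same holds with compact supports, and for $\cH^k$ over $\Z[1/p]$.
\end{prop}

\begin{proof}
Fix $1\le r<d$. By Lemma~\ref{lem:red}, the part of $Y_\Lambda$ where $\mu_{r+1}\ge\alpha\mu_r$ is a disjoint union of pieces, one for each $W\in\Gr(\Lambda)$ of dimension $r$. The piece for $W$ is the space of pairs $(\nu_1,\nu_2)$ with gap at least $\alpha$, modulo $\Gamma_{\Lambda_W}\times\Gamma_{\Lambda/\Lambda_W}$ and common scaling. Rescaling $\nu_2$ identifies it with a product $Q\times[\alpha,\infty)$. Along the resulting rays, the ratios $\mu_{i+1}/\mu_i$ with $i\ne r$ are constant. We claim that $\cF$ is locally constant along the rays.

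Let $\nu$ represent a point of a ray. Choose an orthogonal basis with $e_1,\dots,e_r\in W_\infty$. The ray is obtained by rescaling the norm on the span $V'$ of $e_{r+1},\dots,e_d$. The stabilizer of $\nu$ in $\Gamma$ is an extension, by $\Gamma_N\cap N_\le$, of the stabilizer of $(\nu_1,\nu_2)$. The latter does not change along the ray. The group $\Gamma_N\cap N_\le$ maps onto $N_\le/N_<$, and $N_<$ acts trivially on $\cF_\nu$. So it is enough to compare the $N_\le$-invariants of the stalks.

The group $N_\le$ permutes the standard monomials. The orbit sums are the products
\[
y\cdot\prod_{i\in J}\Sigma(\lambda_i),\qquad \Sigma(\lambda)=\sum_b\,[\lambda+b].
\]
Here $y$ is a standard monomial for $W_\infty$, the product $\prod_{i\in J}[\lambda_i]$ is a standard monomial for $V'$, and $b$ runs over the vectors of $W_\infty$ of norm $\le\nu(\lambda)$ modulo those of smaller norm. At a nearby point of the ray, the norms on $W_\infty$ and on $V'$ have no nonzero value in common. There the products $y\prod[\lambda_i]$ form a basis of the stalk, and the action is trivial.

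If the norm on $V'$ is increased, $\Sigma(\lambda)$ restricts to a power of $p$ times $[\lambda]$. If it is decreased, $\Sigma(\lambda)$ restricts to $[\lambda]+\sum_{b\ne0}[b]$. In both cases the restriction map is triangular with respect to $|J|$, with units on the diagonal. This proves the claim. The claim for $\cH^k$ follows from \eqref{eq:FH} by induction on $k$.

We can therefore remove these collars, for $r=1,\dots,d-1$ in turn, without changing the cohomology. For ordinary cohomology we remove $Q\times(\alpha,\infty)$, and for compact supports we remove $Q\times[\alpha,\infty)$. What is left is the set where $\mu_{r+1}\le\alpha\mu_r$ for all $r$, or the set where all these inequalities are strict. The first is a compact polyhedron, by Mahler's criterion. A cellular cochain complex of a suitable subdivision is the required complex.
\end{proof}

We define
\[
e(\Lambda)=\sum_k(-t)^k\chi(P^k)\in\Z[t],\qquad h(\Lambda)=\chi(Y_\Lambda,\Q)\in\Z,
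\]
and $e(0)=h(0)=1$. The point of the proposition is that $e(\Lambda)$ may be computed after any specialization of $z$. Taking $z=1$ and using \eqref{eq:FH}, we get
\begin{equation}\label{eq:e}
e(\Lambda)=(1-t)\sum_k(-t)^k\chi(Y_\Lambda,\cH^k\otimes\Q).
\end{equation}

\section{Formal Eisenstein series}
\begin{lem}\label{lem:eis}
Let $d\ge2$, and let $m$ be the number of $\Gamma$-orbits of hyperplanes in $V$. Then $\dim H^0(Y_\Lambda,\cH^1\otimes\Q)\ge m-1$.
\end{lem}

\begin{proof}
By strong approximation, the number of orbits of lines depends only on $A$, $I$ and $d$. Applying this to the dual lattice, we see that there are $m$ orbits of lines. Choose $\lambda_1,\dots,\lambda_m\in\Lambda$ spanning representatives, and put
\[
\mathcal{E}_i=\sum_{\lambda\in\Gamma\lambda_i}[\lambda].
\]
Only finitely many lattice vectors have norm below a given bound. By (R1), the sum converges in every stalk of $\cF^1\otimes_R\Q((z))$. It is a $\Gamma$-invariant section.

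Choose a basis $e_1=\lambda_i,e_2,\dots,e_d$, and let $\nu$ be the norm for which it is orthonormal. We can arrange that $\nu>1$ on $\Lambda\setminus F\lambda_i$. The only vector of $\Gamma\lambda_i$ on the line $F\lambda_i$ is $\lambda_i$, because a unit of $A$ congruent to $1$ modulo $I$ equals $1$. So the coefficient of $[e_1]$ in the germ of $\mathcal{E}_k$ at $\nu$ lies in $\delta_{ik}+z\Q[[z]]$. It follows that the $\mathcal{E}_i$ are linearly independent.

Thus $H^0(P^1\otimes_R\Q((z)))$ has dimension at least $m$. The kernel of a matrix can only grow under specialization, so $\dim H^0(Y_\Lambda,\cF(1)^1\otimes\Q)\ge m$. Now use \eqref{eq:FH}.
\end{proof}

\chapter{The open stratum and the punctured neighbourhoods}
We express the cohomology of $M_\Lambda$, and the stalks of $Rj_*\Ql$, in terms of the sheaves of the previous chapter. Both rest on one computation of the fibre over a point of the building.

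\section{The fibre over a norm}
Write $\Lambda=\Lambda_W\oplus\Lambda'$ and $V=W\oplus V'$, with $V'\neq0$ and $r=\dim W\ge0$. Let $K\supset C$ be a complete algebraically closed field with $|K^\times|=\mathbb{R}_{>0}$. Let $x\colon W_\infty\to K$ be injective and linear, and let $\nu$ be a norm on $V'_\infty$. If $r>0$, assume that $\mu_1(\nu)\ge\alpha\mu_r(|x|)$.

Let $Z$ be the $K$-analytic space of linear maps $w\colon V'_\infty\to K$ such that, for every $\lambda$, the distance from $w(\lambda)$ to $x(W_\infty)$ is $\nu(\lambda)$. The group $N$ acts on $Z$ by translation. For $\lambda\in\Lambda'$ put
\[
u(\lambda)=w(\lambda)\prod_{0\ne b\in I\Lambda_W}\bigl(1-w(\lambda)/x(b)\bigr).
\]
This function is $\Gamma_N$-invariant and additive in $\lambda$, and it is invertible when $\lambda\ne0$. For an invertible function $u$, we write $\{u\}$ for its Kummer class in $H^1(-,\Z/\ell^n(1))$. This class is zero if $|u-1|<1$ everywhere.

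\begin{lem}\label{lem:fibre}
The rule $[\lambda]\mapsto\{u(\lambda)\}$, for $0\neq\lambda\in\Lambda'$, defines an isomorphism of algebras
\[
\cF(q^r)_\nu\otimes\Z/\ell^n\ \cong\ \bigoplus_kH^k(\Gamma_N\bsl Z,\Z/\ell^n(k)).
\]
\end{lem}

\begin{proof}
Choose an orthogonal basis $e_i$ of $V'_\infty$, with $\rho_i$ and $B_i$ as before. Let $W_{\le\rho}$ and $W_{<\rho}$ be the balls for the norm $|x|$, and let $\overline{W}_\rho=W_{\le\rho}/W_{<\rho}$.

The space $Z$ is the disjoint union of the translates, indexed by $N/N_\le$, of the affinoid $Z^0$ defined by
\[
|w(e_i)|\le\rho_i,\qquad |w(\lambda)-x(b)|\ge\rho_i\quad(\lambda\in B_i,\ b\in\overline{W}_{\rho_i}).
\]
Forgetting the coordinates $w(e_i)$ one at a time, starting from the last, presents $Z^0$ as a tower of relative curves. The fibre of the $i$-th curve is a closed disc of radius $\rho_i$, minus distinct open discs of the same radius indexed by $B_i\times\overline{W}_{\rho_i}$. Its $H^1$ is free on the classes $\{w(\lambda)-x(b)\}$, and its $H^2$ is zero. By the Leray--Hirsch theorem, the cohomology of $Z^0$ is free on the products
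\[
\prod_{i\in J}\{w(\lambda_i)-x(b_i)\},\qquad \lambda_i\in B_i,\ b_i\in\overline{W}_{\rho_i}.
\]

By Lemma~\ref{lem:red}, $\Gamma_N\bsl Z$ is the quotient of $Z^0$ by the finite $p$-group $\Gamma_N\cap N_\le$, which maps onto $N_\le/N_<$. This group permutes the basis above. It fixes $J$ and the $\lambda_i$, and acts transitively on the tuples $(b_i)$. So the cohomology of $\Gamma_N\bsl Z$ is free on the orbit sums.

Normalize the Haar measure on $W_\infty$ so that $I\Lambda_W$ has covolume $1$. For $0\ne\lambda\in V'_\infty$ put
\[
\kappa(\lambda)=\mathrm{vol}(W_{<\nu(\lambda)})\sum_{b\in\overline{W}_{\nu(\lambda)}}\{w(\lambda)-x(b)\}.
\]
The volume is a power of $p$. For $\lambda\in\Lambda'$, Lemma~\ref{lem:red} shows that each coset $b$ contains exactly $\mathrm{vol}(W_{<\nu(\lambda)})$ points of $I\Lambda_W$. The factors of $u(\lambda)$ with $|x(b)|>\nu(\lambda)$ have a product congruent to $1$. Hence $\kappa(\lambda)=\{u(\lambda)\}$.

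The classes $\kappa(\lambda)$ satisfy (R3). They satisfy (R1) with $z=q^r$, since $W_\infty$ has dimension $r$. For vectors of $\Lambda'$, (R2) is the Steinberg relation applied to $u(\lambda_1)+u(\lambda_2)+u(\lambda_3)=0$. The general case of (R2) follows by scaling and density. We thus have a homomorphism, and it takes the standard monomials to unit multiples of the orbit sums.
\end{proof}

\section{The open stratum}
\begin{prop}\label{prop:open}
The $\infty$-weights of $H^i(M_\Lambda)$ are even, and
\[
H^i(M_\Lambda)[2k]\cong H^{i-k}(Y_\Lambda,\cH^k\otimes\Ql).
\]
The same holds with compact supports, compatibly with the maps $H_c^*\to H^*$. In particular
\begin{equation}\label{eq:eM}
e(\Lambda)=(1-t)\,[H^*(M_\Lambda)].
\end{equation}
\end{prop}

\begin{proof}
The map $\rho\colon M_\Lambda^{\an}\to Y_\Lambda$ given by $x\mapsto|x|$ is proper. Up to a finite $p$-group, its fibres are the spaces $Z$ for $W=0$, with the normalization $w(e_1)=1$. The proof of Lemma~\ref{lem:fibre} shows that their cohomology is free on the products of the classes $\{w(\lambda_i)/w(e_1)\}$, $i\ge2$. So $R^k\rho_*\Z/\ell^n=\cH^k\otimes\Z/\ell^n(-k)$, Galois equivariantly.

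By Proposition~\ref{prop:finite}, the terms of the two Leray spectral sequences are finite, and we may pass to the limit over $n$. Rationally, the $k$-th row has $\infty$-weight $2k$. This gives the isomorphisms, and \eqref{eq:eM} follows from \eqref{eq:e}.
\end{proof}

\section{The direct image at the boundary}
\begin{prop}\label{prop:boundary}
Let $W\ne0,V$ have dimension $r$, and put $\Lambda'=\Lambda/\Lambda_W$. The restriction of $R^bj_*\Ql$ to $S_W$ is lisse, with unipotent geometric monodromy. Its stalk at $s\in S_W(\Fb)$ is of Tate type, and
\[
\gr_{2k}(R^bj_*\Ql)_s\cong H^{b-k}(Y_{\Lambda'},\cF(q^r)^k\otimes\Ql).
\]
In particular $[(Rj_*\Ql)_s]=e(\Lambda')$.
\end{prop}

\begin{proof}
Put $T=T_c\cap M_\Lambda^{\an}$, with $c>\alpha$ large. By Lemma~\ref{lem:red}, $T$ is the quotient of $\{x\in\Omega_V:\gap_W(|x|)>c\}$ by the stabilizer of $W$. We write a point of this set as a pair $(x,w)$, with $x\in\Omega_W$ and $w$ a linear map on $V'_\infty$. Taking $x$, the class of the quotient norm, and the gap defines a map
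\[
\phi\colon T\to S_W^{\an}\times Y_{\Lambda'}\times(c,\infty).
\]
We give the first factor its \'etale topology and the others their usual topology.

The inverse image of a compact set under $\phi$ is compact. So the stalks of $R^k\phi_*\Z/\ell^n$ are the cohomology groups of the geometric fibres. These fibres are the spaces $\Gamma_N\bsl Z$, divided by the stabilizer of $\nu$ in $\Gamma_{\Lambda'}$. The functions $u(\lambda)$ exist in families over $\Omega_W$. Changing the lift or the normalization of $x$ multiplies them by units on the base, which does not affect their classes on the fibres. By Lemma~\ref{lem:fibre}, $R^k\phi_*\Z/\ell^n$ is therefore the inverse image of $\cF(q^r)^k\otimes\Z/\ell^n(-k)$ from $Y_{\Lambda'}$.

We obtain a spectral sequence of sheaves on $S_W^{\an}$,
\begin{equation}\label{eq:ss}
E_2^{a,k}=H^a\bigl(Y_{\Lambda'},\cF(q^r)^k\otimes\Z/\ell^n\bigr)(-k)\ \Longrightarrow\ R^{a+k}(f|_T)_*\Z/\ell^n .
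\end{equation}
By Proposition~\ref{prop:finite} and its proof, the $E_2$-terms are finite constant sheaves. They do not depend on $c$. So the abutment is locally constant and independent of $c$, and it has a filtration of length at most $d$ with constant graded pieces.

Restriction gives a map from the abutment to $(R^bj_*\Z/\ell^n)|_{S_W^{\an}}$. By (S3) it is bijective on stalks at classical points. Its target is the analytification of a constructible sheaf, so it is an isomorphism. A connected finite \'etale cover of $S_W$ stays connected after analytification. Hence $R^bj_*\Z/\ell^n$ is lisse on $S_W$, and its geometric monodromy is unipotent of index at most $d$. Passing to the limit gives the first assertion.

Now let $a\in A$ be nonconstant. The map $(x,w)\mapsto(x,aw)$ descends to an endomorphism $\tau$ of $T$ over $S_W^{\an}$, defined over $F_\infty$. It induces the identity on $Y_{\Lambda'}$ and multiplies the gap by $|a|$. It pulls $u(\lambda)$ back to $u(a\lambda)$. By (R1), it acts on the $k$-th row of \eqref{eq:ss} by the scalar $|a|^{rk}$. These scalars are distinct, because $r\ge1$.

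So \eqref{eq:ss} degenerates rationally, and the eigenspaces of $\tau$ split the stalk at $s$. The splitting commutes with an open subgroup of the Galois group at $\infty$. That subgroup acts on the $k$-th summand as on $\Ql(-k)$. Thus $\theta=0$ on the stalk, and its $\infty$-weights are even. By \eqref{eq:WM}, the stalk is of Tate type, with the stated graded pieces.
\end{proof}

\chapter{The interior cohomology}
We show that the middle interior cohomology has the same dimension in every $\infty$-weight that can occur. In this chapter $d\ge2$ and $G=\SL(V_\infty)$.

\section{Some known results}\label{sec:known}
\subsection{}
Harder \cite{Har} proved that
\begin{equation}\label{eq:harder}
H^i(Y_\Lambda,\Q)=0\qquad(0<i<d-1),
\end{equation}
and that $g(\Lambda)=\dim H^{d-1}(Y_\Lambda,\Q)$ is the multiplicity of the Steinberg representation $\St$ in $L^2(\Gamma\bsl G)$.

\subsection{}
The sheaf $\cH^k\otimes\mathbb{C}$ has no higher cohomology on $X_\Lambda$ \cite{dS,GK}. Its space of sections is the dual of a generalized Steinberg representation $v_k$, attached to a parabolic subgroup of corank $k$ \cite{SS,AA}. So the chain complex of $X_\Lambda$ with coefficients in the dual system is a projective resolution of $v_k$.

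For a representation $\pi$ of $G$, put
\[
C^i(\pi)=\bigoplus_\sigma(\cH^k_\sigma\otimes\pi)^{G_\sigma},
\]
where $\sigma$ runs over the $i$-dimensional faces of a fixed chamber. For smooth $\pi$, this complex computes $\Ext^i_G(v_k,\pi)$.

\subsection{}
If $\pi$ is irreducible and one of these groups is nonzero, then $\pi$ has the same cuspidal support as the trivial representation. If $\pi$ is also unitary, it is trivial or Steinberg, by a theorem of Casselman \cite[XI, \S4]{BW}.

The group $\Ext^i_G(v_k,\St)$ has dimension $1$ for $i=d-1-k$, and is zero otherwise. The group $\Ext^i_G(v_k,\mathbb{C})$ has dimension $1$ for $i=k$, and is zero otherwise \cite{Or,Da}.

\section{Invariant cocycles}
\begin{lem}\label{lem:inv}
Let $0<k<d$. A $G$-invariant cocycle on $X_\Lambda$ with coefficients in $\cH^k\otimes\mathbb{C}$ has trivial class in $H^*(Y_\Lambda,\cH^k\otimes\mathbb{C})$.
\end{lem}

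\begin{proof}
The discriminant is a $\Gamma$-invariant invertible function on the cone over $\Omega_V$, homogeneous of nonzero degree. By Lemma~\ref{lem:fibre} with $W=0$, its Kummer class gives a section $\xi$ of $\cF(1)^1\otimes\Ql$ on $Y_\Lambda$ with $\partial\xi\ne0$. Multiplication by a multiple of $\xi$ splits \eqref{eq:FH} on $Y_\Lambda$. So it is enough to show that the complex of $G$-invariant cochains with coefficients in $\cF(1)^k\otimes\mathbb{C}$ is acyclic.

The degree $i$ part of the Orlik--Solomon algebra of a finite projective geometry is the sum of the Steinberg modules of the subspaces of dimension $i$. These have no invariants under the special linear group for $i\ge2$. So the $G_\sigma$-invariants in $\cF(1)_\sigma\otimes\mathbb{C}$ form an exterior algebra, on as many generators as $\sigma$ has vertices.

Let the chamber be given by lattices $L_0\supset L_1\supset\dots\supset L_d=\varpi L_0$, with $\varpi$ a uniformizer. Let $f_i$ be the invariant at the vertex $L_i$, the sum of the symbols of the lines in $L_i/\varpi L_i$. On the open chamber, let $\epsilon_i$ be the symbol of a vector of $L_i\setminus L_{i+1}$. With indices modulo $d$, we have
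\[
f_i=\sum_{a=0}^{d-1}q^{d-1-a}\epsilon_{i+a},\qquad\text{hence}\qquad qf_i-f_{i+1}=(q^d-1)\epsilon_i .
\]
So the $f_i$ are independent on the open chamber. It follows that the invariants at $\sigma$ form the exterior algebra on the $f_i$ with $i$ a vertex of $\sigma$.

Our complex is thus a direct sum over the sets $J$ of $k$ vertices. The summand for $J$ is the complex of cochains of the chamber supported on the faces containing $J$. It is acyclic, because $J$ is neither empty nor the set of all vertices.
\end{proof}

\section{The weights at infinity}
\begin{prop}\label{prop:interior}
Let $E=H^{d-1}_!(M_\Lambda)$. Then $E[0]=H^{d-1}(Y_\Lambda,\Ql)$, and $\theta^k\colon E[2k]\to E[0]$ is an isomorphism for $0\le k\le d-1$. No other $\infty$-weights occur. In particular the kernel of $\theta$ is $E[0]$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:open}, $E[2k]=H_!^{d-1-k}(Y_\Lambda,\cH^k\otimes\Ql)$. In the top degree, the homology of $Y_\Lambda$ injects into its Borel--Moore homology. So $H_c^{d-1}(Y_\Lambda)\to H^{d-1}(Y_\Lambda)$ is surjective, which gives $E[0]$.

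Since $M_\Lambda$ is smooth, $E$ is pure of weight $d-1$. By \eqref{eq:WM}, $\theta^{d-1}\colon E[2d-2]\to E[0]$ is bijective, so each $\theta^k\colon E[2k]\to E[0]$ is surjective. It remains to show that $\dim E[2k]\le g(\Lambda)$.

The square integrable cochains on $Y_\Lambda$ with coefficients in $\cH^k\otimes\mathbb{C}$ form the complex $C^\bullet(L^2(\Gamma\bsl G))$. A cocycle with finite support is the sum of a harmonic cochain and an $L^2$-limit of coboundaries. Such a limit vanishes on all finite cycles, so it is a coboundary in the complex of all cochains. Hence every interior class is represented by a harmonic cochain.

Decompose $L^2(\Gamma\bsl G)$ as a direct integral of irreducible unitary representations. By Section~\ref{sec:known}, only $\St$ and the trivial representation carry harmonic cochains. In degree $d-1-k$, the first contributes a space of dimension $g(\Lambda)$. The second contributes only when $2k=d-1$, and then its contribution has trivial class by Lemma~\ref{lem:inv}.
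\end{proof}

The proof also shows that the space of harmonic $i$-cochains with coefficients in $\cH^k$ has dimension $g(\Lambda)\delta_{i+k,d-1}+\delta_{i,k}$. By Theorem~\ref{thm:comp}, this is the dimension of $\IH^{i+k}(\Mb_\Lambda)[2k]$. In this sense intersection cohomology agrees with $L^2$-cohomology.

\chapter{Proof of the theorems}
We prove three statements together, by induction on $d$.
\begin{itemize}
\item[($A_d$)] For every lattice $\Lambda$ of rank $d$,
\[
\sum_{W\in\Gr(\Lambda)}t^{d-\dim W}\,h(\Lambda/\Lambda_W)\,e(\Lambda_W)=h(\Lambda).
\]
\item[($B_d$)] Theorem~\ref{thm:stalk} holds in rank $d$.
\item[($C_d$)] Theorem~\ref{thm:comp} holds in rank $d$.
\end{itemize}
For $d=1$ we have $e(\Lambda)=1-t$ and $h(\Lambda)=1$, so ($A_1$) holds. Statement ($B_1$) is trivial, and ($C_1$) is empty. Propositions~\ref{prop:B}, \ref{prop:C} and \ref{prop:A} make up the inductive step. We put $n=d-1$, and often drop the subscript $\Lambda$.

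\section{Duality along the strata}
\subsection{}
Let $\cD$ be the category of bounded constructible complexes on $\Mb$ whose cohomology sheaves, on each stratum, are lisse and geometrically unipotent, with stalks of Tate type. It is generated under extensions and shifts by the objects $j_{W!}E$. Here $j_W$ is the inclusion of $S_W$, and $E$ is a Galois representation of Tate type, viewed as a geometrically constant sheaf. For $K\in\cD$, let $[K]_W\in\Z[t^{\pm1}]$ be $[K_s]$ for any $s\in S_W(\Fb)$.

Let $\D$ be Verdier duality, shifted and twisted so as to fix the constant sheaf on $M$. Then
\begin{equation}\label{eq:dual}
\D(j_{W!}E)=Rj_{W*}E^\vee(-c_W)[-2c_W].
\end{equation}
The functor $Rj_{W*}$ is the direct image for $M_{\Lambda_W}\subset\Mb_{\Lambda_W}$, followed by $\iota_{W*}$. The map $\iota_W$ sends each stratum isomorphically onto a stratum. So Proposition~\ref{prop:boundary} shows that $\cD$ is stable under $\D$.

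It follows that $\cD$ is stable under the operations that define intermediate extensions. In particular it contains $\IC_W=\iota_{W*}\IC$. The composition factors of a perverse sheaf in $\cD$ are of the form $\IC_W\otimes E[n-c_W]$, with $E$ of Tate type.

\subsection{}
Let $s\in S_U$. As $\Gamma_{\Lambda_U}$ acts freely on $\Omega_U(C)$, the points of $\coprod_W\Mb_{\Lambda_W}$ above $s$ correspond to the $\Gamma_{\Lambda/\Lambda_U}$-orbits of subspaces $W/U$ of $V/U$. From \eqref{eq:dual} and Proposition~\ref{prop:boundary} we get, for $K\in\cD$,
\begin{equation}\label{eq:bar}
[\D K]_U(t)=\sum_{W/U\in\Gr(\Lambda/\Lambda_U)}t^{c_W}\,[K]_W(t^{-1})\,e(\Lambda_W/\Lambda_U).
\end{equation}

\section{The stalks of the intersection complex}
\begin{prop}\label{prop:B}
If $(A_{d'})$ and $(B_{d'})$ hold for all $d'<d$, then $(B_d)$ holds.
\end{prop}

\begin{proof}
The right side of \eqref{eq:bar} defines an additive operator on families of Laurent polynomials indexed by the strata. The family $([\IC]_W)$ is fixed by it, since $\D\IC=\IC$. The family $(h(\Lambda/\Lambda_W))$ is also fixed, by ($A_{d'}$) applied to the lattices $\Lambda/\Lambda_U$. Both families equal $1$ at $W=V$.

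For $W\ne V$, both involve only powers of $t$ with exponent less than $c_W/2$. Indeed, the stalk of $\IC$ vanishes in degrees $b\ge c_W$, and has weights at most $b$ in degree $b$. Suppose the families differ, and let $\delta$ be their difference at a stratum of maximal dimension where it is nonzero. Then $\delta(t)=t^{c_W}\delta(t^{-1})$, which contradicts the bound on the exponents. Hence
\[
[\IC]_W=h(\Lambda/\Lambda_W)\qquad\text{for all }W.
\]

So far we have only an Euler characteristic, in which positive weights might cancel. To exclude this, note that $j$ is affine, so that $j_!\Ql[n]$ is perverse. Let $\IC_W\otimes E_W[n-c_W]$ be the sum of its composition factors with support the closure of $S_W$. Then $E_V=\Ql$, and
\[
\sum_W(-1)^{c_W}[E_W]\,[\IC_W]_U=\delta_{U,V}\qquad\text{for all }U.
\]
The matrix $([\IC_W]_U)$ is unitriangular. Its entries are integers, by the previous paragraph and by ($B_{d'}$). So each $[E_W]$ is a constant. Since $E_W$ is a true representation of Tate type, it has weight $0$.

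The cone of $j_!\Ql\to\IC$ is a successive extension of shifts of the $\IC_W\otimes E_W$ with $W\ne V$. By ($B_{d'}$), its stalks have weight $0$. Therefore so do the stalks of $\IC$.

Dually, the cone of $\IC\to Rj_*\Ql$ is a successive extension of shifts of the $\IC_W\otimes E_W^\vee(-c_W)$ with $W\neq V$. Its stalks have positive weights. So the cohomology of $\IC_s$ is $\gr_0$ of the cohomology of $(Rj_*\Ql)_s$, which is computed in Proposition~\ref{prop:boundary}.
\end{proof}

\section{Restriction to the boundary divisors}
\begin{prop}\label{prop:C}
If $(B_d)$, $(B_{d-1})$ and $(C_{d-1})$ hold, then $(C_d)$ holds.
\end{prop}

\begin{proof}
For $d=2$, $\Mb$ is a smooth projective curve and the statement is clear. Let $d\ge3$. Let $D_1,\dots,D_m$ be the varieties $\Mb_{\Lambda_W}$ for the hyperplanes $W\in\Gr(\Lambda)$, and let $D_k^\circ$ be their open strata. We omit Tate twists. By (S1), $\eta$ acts as zero on $H_c^*(M)$.

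\medskip\noindent\emph{Step 1: the restriction map.}
As $\Mb$ is normal, there is a triangle $\Ql\to\IC\to\tau_{\ge1}\IC$. The cohomology sheaves of $\tau_{\ge1}\IC$ have weight $0$ and lie in positive degrees. So $H^i(\Mb,\tau_{\ge1}\IC)$ has weights at most $i-1$, and
\[
\gr_iH^i(\Mb)\xrightarrow{\ \sim\ }\IH^i(\Mb).
\]
The same holds for each $D_k$.

The map $\coprod D_k\to\partial M=\Mb\setminus M$ is finite and surjective. It is therefore injective on $\gr_iH^i$: the cokernel of the map of constant sheaves has weight $0$, so its $H^{i-1}$ has weights less than $i$. We obtain an exact sequence, compatible with $\eta$,
\begin{equation}\label{eq:res}
H_c^i(M)\to\IH^i(\Mb)\xrightarrow{\ \res\ }\bigoplus_k\IH^i(D_k).
\end{equation}

\medskip\noindent\emph{Step 2: the degree $2n-2$.}
The group $\IH^1(\Mb)$ is pure of weight $1$, and injects into $H^1(M)$. The $\infty$-weights of $H^1(M)$ are $0$ and $2$, and $H^1(M)[0]=H^1(Y_\Lambda)=0$ by \eqref{eq:harder}. By \eqref{eq:WM}, $\IH^1(\Mb)=0$. By duality, $\IH^{2n-1}(\Mb)=0$.

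The support conditions on $\IC$ show that $\tau_{\ge1}\IC$ has no cohomology above degree $2n-3$. Hence $H^{2n-1}(\Mb)=0$, and we have an exact sequence
\[
H^{2n-2}(\Mb)\to H^{2n-2}(\partial M)\to H_c^{2n-1}(M)\to0.
\]
The middle term has dimension $m$. The last is dual to $H^1(M)$, so it has dimension at least $m-1$, by Proposition~\ref{prop:open} and Lemma~\ref{lem:eis}. Thus in degree $2n-2$, the image of $\res$ is the line spanned by $\res(\eta^{n-1})$.

\medskip\noindent\emph{Step 3: restrictions of primitive classes.}
Let $P^i\subset\IH^i(\Mb)$ be the primitive part, for $0<i\le n$, and let $y\in P^i$. By ($C_{d-1}$), the $k$-th component of $\res(y)$ has the form $a_k\eta^{i/2}+y_k$. Here $a_k=0$ if $i$ is odd. The class $y_k$ lies in $H_!^{n-1}(D_k^\circ)$, is killed by $\eta$, and is zero unless $i=n-1$. We claim that all the $a_k$ vanish.

Let $i$ be even. The class $\eta^{n-1-i/2}y$ restricts to $(a_k\eta^{n-1})_k$. By Step~2, the $a_k$ have a common value $a$. Then $\eta^{n-1-i/2}y-a\eta^{n-1}$ comes from $H_c^*(M)$, so it is killed by $\eta$. This gives $\eta^{n-i/2}y=a\eta^n$. The left side is zero because $y$ is primitive and $i\ge2$. So $a=0$.

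\medskip\noindent\emph{Step 4: conclusion.}
As $M$ is smooth and affine, $H_c^i(M)=0$ for $i<n$. If $0<i<n-1$, then $\res(P^i)=0$ by Step~3, and \eqref{eq:res} gives $P^i=0$.

For $i=n-1$, the same argument shows that $\res$ embeds $P^{n-1}$ in $\bigoplus_kH_!^{n-1}(D_k^\circ)$. Suppose $P^{n-1}\ne0$. It contains a nonzero vector killed by $\theta$, so $P^{n-1}[0]\ne0$ by Proposition~\ref{prop:interior}. On the other hand $\res(\eta P^{n-1})=0$, so $\eta P^{n-1}$ comes from $H_c^{n+1}(M)$. The pairing between $P^{n-1}$ and $\eta P^{n-1}$ is perfect, by the hard Lefschetz theorem. Hence $P^{n-1}$ injects into $H^{n-1}(M)$. But $H^{n-1}(M)[0]=H^{n-1}(Y_\Lambda)=0$ by \eqref{eq:harder}. This contradiction shows that $P^{n-1}=0$.

Finally, $\res(P^n)=0$, so $P^n$ lies in the image of $H_c^n(M)$. That image is killed by $\eta$, so it equals $P^n$. The pairing on $P^n$ is perfect, so $P^n$ injects into $H^n(M)$. Its image is $H_!^n(M)$.
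\end{proof}

\section{The identity between Euler characteristics}
\begin{prop}\label{prop:A}
Let $d\geq2$. If $(B_d)$ and $(C_d)$ hold, then $(A_d)$ holds.
\end{prop}

\begin{proof}
By \eqref{eq:harder}, $h(\Lambda)=1+(-1)^ng(\Lambda)$. So ($C_d$) and Proposition~\ref{prop:interior} give
\[
[\IH^*(\Mb)]=h(\Lambda)(1+t+\dots+t^n).
\]
By ($B_d$), the class of $\IC$ in the Grothendieck group of $\cD$ is $\sum_Wj_{W!}E'_W$, with $E'_W$ virtual of weight $0$ and dimension $h(\Lambda/\Lambda_W)$. Apply $\D$, use \eqref{eq:dual}, and take cohomology. We get
\[
[\IH^*(\Mb)]=\sum_{0\ne W\in\Gr(\Lambda)}t^{c_W}\,h(\Lambda/\Lambda_W)\,[H^*(M_{\Lambda_W})].
\]
Multiply both expressions by $1-t$ and use \eqref{eq:eM}:
\[
\sum_{0\ne W\in\Gr(\Lambda)}t^{c_W}\,h(\Lambda/\Lambda_W)\,e(\Lambda_W)=(1-t^d)\,h(\Lambda).
\]
Adding the term $t^dh(\Lambda)$ for $W=0$ gives ($A_d$).
\end{proof}

The induction is complete, and Theorems~\ref{thm:comp} and \ref{thm:stalk} are proved.

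\section{Proof of Theorem~\ref{thm:main}}
The class $\eta$ is compatible with the Galois action and with the Hecke maps. So Theorem~\ref{thm:comp} gives an equivariant decomposition
\[
\varinjlim_I\IH^*(\Mb_{I,\Fb})=\bigoplus_{k=0}^{d-1}\varinjlim_IH^0(M_{I,\Fb})(-k)\ \oplus\ E,
\qquad E=\varinjlim_IH_!^{d-1}(M_{I,\Fb}).
\]
The first summand is (1) in the theorem. It remains to identify $E$.

The limit of the top homology groups of the $Y_\Lambda$ is the space of cusp forms with Steinberg component at $\infty$. It is isomorphic to $\bigoplus_\pi\pi^\infty$; see \cite{KY}, which rests on \cite{Har} and on multiplicity one. The set of such $\pi$ is stable under taking contragredients, so $E[0]\cong\bigoplus_\pi\pi^\infty$ as well.

The operator $\theta$ and the decomposition by $\infty$-weights commute with $\GL_d(\A^\infty)$. By Proposition~\ref{prop:interior},
\[
E=\bigoplus_\pi\pi^\infty\otimes\sigma'(\pi),
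\]
where $\sigma'(\pi)$ has dimension $d$ and $\theta^{d-1}\ne0$ on it. It is pure of weight $d-1$, so \eqref{eq:WM} shows that it is irreducible.

Recall the composition factors of $j_!\Ql[n]$ from the proof of Proposition~\ref{prop:B}. They show that the irreducible Galois constituents of $\bigoplus_iH_c^i(M_\Lambda)$ are, with multiplicities, among those of $\IH^*(\Mb_\Lambda)$ and of the $\IH^*(\Mb_{\Lambda_W})\otimes E_W$ with $W\ne V$. On the latter we have $\theta^{d-1}=0$. So all the constituents with $\theta^{d-1}\ne0$ are accounted for by the quotient $H_!^{d-1}(M_\Lambda)$ of $H_c^{d-1}(M_\Lambda)$.

Hence $\pi^\infty\otimes\sigma'(\pi)$ occurs with multiplicity $(-1)^{d-1}$ in $\sum_i(-1)^i\varinjlim_IH_c^i(M_{I,\Fb})$. By Laumon's theorem, $\sigma'(\pi)$ is a constituent of $\sigma(\pi)$. Both have dimension $d$, so they are isomorphic.\qed

\end{document}
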